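\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\BC}{\mathbb C}\newcommand{\BZ}{\mathbb Z}\newcommand{\BE}{\mathbb E}
\newcommand{\p}{\mathbb P}\newcommand{\pt}{\mathsf p}\newcommand{\one}{\mathbf 1}
\newcommand{\CA}{\mathcal A}\newcommand{\CB}{\mathcal B}\newcommand{\CC}{\mathcal C}
\newcommand{\CD}{\mathcal D}\newcommand{\CF}{\mathcal F}\newcommand{\CN}{\mathcal N}
\newcommand{\bA}{\mathbf A}\newcommand{\bC}{\mathbf C}
\newcommand{\tA}{\widetilde A}\newcommand{\tC}{\widetilde C}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\Mbar}{\overline M}\newcommand{\red}{\mathsf{red}}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Coeff}{Coeff}

\title{Descendents on a K3 surface: Hodge classes and\\ products with semisimple targets}
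\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a closed formula for the reduced descendent Gromov--Witten invariants of a K3 surface $S$ in primitive classes, twisted by an arbitrary semisimple cohomological field theory. It covers all Hodge integrals with descendents, and all descendent invariants of $S\times X$ for Fano varieties $X$ with semisimple small quantum cohomology. We deduce theta function formulas for stationary linear Hodge integrals, and for stationary invariants of $S\times\p^1$ in every genus and every degree over $\p^1$. The untwisted case gives Oberdieck's conjectures on the stationary theory and on polynomiality.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}
\subsection{State of the art}
Let $S$ be a projective K3 surface with point class $\pt$, and let $\beta\in H_2(S,\BZ)$ be primitive and effective. Maulik, Pandharipande and Thomas \cite{MPT} gave an algorithm for tautological integrals over the reduced class $[\Mbar_{g,n}(S,\beta)]^{\red}$. The basic closed evaluations are the Bryan--Leung formula for point insertions \cite{BL} and the Katz--Klemm--Vafa (KKV) formula for $\lambda_g$, proven in \cite{MPT}.

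Oberdieck \cite{O1} conjectured a formula for the stationary descendents, that is, those of classes of positive degree. He proved a recursion which removes descendents of $1$ when enough hyperbolic planes are orthogonal to the insertions, and he conjectured a polynomial dependence on the descendent indices. Less is known in the presence of Hodge classes or of a second factor. The relative theory of $S\times\p^1$ in degree at most $2$, some series in higher degree, and several linear Hodge integrals were evaluated in \cite{O2}. A formula for stationary stable pairs on $S\times\BC$ was conjectured in \cite{OS}.

We treat descendents, Hodge classes and products together, with no condition on the insertions. The class $\beta$ remains primitive throughout. Imprimitive classes would follow from the multiple cover conjecture, which Oberdieck and Pandharipande \cite{OP} have reduced to a GW/PT correspondence.

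\subsection{The main formula}
Let $\Delta=q\prod_{n\ge1}(1-q^n)^{24}$, and let $G_k=-\frac{\mathrm B_k}{2k}+\sum_{n\geq1}\sum_{d|n}d^{k-1}q^n$ for even $k\geq2$. Set
\[
\Theta(z)=z\exp\Big(-2\sum_kG_k\frac{z^k}{k!}\Big),\qquad \zeta=\Theta'/\Theta,\qquad \wp=-\zeta'-2G_2 .
\]
For Laurent series $f,g$ in $z$ put
\[
A(f)=\Res_{z=0}f,\qquad C(f,g)=-\Res_{z_1=0}\Res_{z_2=0}f(z_1)g(z_2)\big(\wp(z_1-z_2)+2G_2\big).
\]
With two parameters $\sigma,b$, and for $k,l\ge0$, define
\begin{gather*}
\xi=\big(\sigma^2(\wp-4G_2)-2b\big)^{1/2}=\frac\sigma z+\dots,\qquad f_k=\frac{(-1)^k\xi^{2k+1}}{(2k+1)!!},\\
A_k(\sigma,b)=A(f_k),\qquad C_{kl}(\sigma,b)=C(f_k,f_l).
\end{gather*}
At $(\sigma,b)=(1,0)$ the series $A_k$, $B_k=C_{k+1,0}$ and $C_{kl}$ are those of \cite{O1}.

Let $\Omega$ be a semisimple cohomological field theory (CohFT) with unit on $(V,\eta,\one)$. Let $e_1,\dots,e_N$ be the orthonormal basis of rescaled idempotents, and write $\one=\sum_cy_ce_c$. By \cite{Tel}, $\Omega$ is obtained from its degree zero part by an $R$-matrix. Its leg and edge factors are
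\[
P(\psi)=R(\psi)^{-1}=\sum_kP_k\psi^k,\qquad \frac{1-P(\psi)P(\psi')^T}{\psi+\psi'}=\sum_{k,l}K_{kl}\psi^k\psi'^l .
\]
We regard $K$, and multiplication by $P$, as matrices in the basis $e_c\psi^k$.

Consider a formal insertion $\gamma\in V\otimes H^*(S)[[\psi]]$, and write
\[
\gamma=t\cdot1+\varphi+s\cdot\pt,\qquad Y=\one-(t-t_0)/\psi,
\]
with $t,s\in V[[\psi]]$ and $\varphi\in V\otimes H^2(S)[[\psi]]$. A subscript $k$ denotes the coefficient of $\psi^k$. The twisted potential is
\[
\CF^\Omega_\beta(\gamma)=\sum_{g,n}\frac{u^{2g-2}}{n!}\int_{[\Mbar_{g,n}(S,\beta)]^{\red}}\Omega_{g,n}\big(\gamma(\psi_1),\dots,\gamma(\psi_n)\big).
\]
Here $\Omega_{g,n}$ is pulled back from $\Mbar_{g,n}$, classes on $S$ are pulled back by evaluation, and the $\psi_i$ are the descendent classes. For $g=0$, $n\le2$ we define $\Omega$ by adding unit insertions. The term $(g,n)=(1,0)$ is defined by the divisor equation. Let $\CF_0^\Omega$ be the same series for constant maps with the ordinary virtual class, and put
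\[
Z^\Omega_\beta=\CF^\Omega_\beta\exp(\CF^\Omega_0).
\]
For $\Omega=1$ and $u=1$ this is the partition function of \cite{O1}.

Fix $a\in\{1,\dots,N\}$ and variables $\sigma,b_1,\dots,b_N$. Let $\bA$ be the row vector with entries $A_k(\sigma,b_a)$ at $e_a\psi^k$ and zero elsewhere. Let $\bC$ be block diagonal, with $a$-th block $(C_{kl}(\sigma,b_a))$ and $c$-th block $(C_{kl}(0,b_c))$ for $c\ne a$. Define a linear form, a bilinear form and a scalar by
\[
\tA=\bA(1-K\bC)^{-1}P,\qquad \tC=P^T\bC(1-K\bC)^{-1}P,\qquad \tilde q=q\,e^{-\bA(1-K\bC)^{-1}K\bA^T}.
\]
These are power series in $\sigma$ and the $b_c$. The equations
\begin{equation}\label{constraints}
\tA(Y)=u,\qquad \tC(e_c,Y)=\eta(e_c,t_0)\quad(c=1,\dots,N)
\end{equation}
have a unique formal solution $(\sigma,b_1,\dots,b_N)$ vanishing at $u=t=0$. Let $J$ be the Jacobian determinant of their left sides in these unknowns.

\begin{thm}\label{main}
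For every semisimple CohFT $\Omega$ and every primitive effective $\beta$,
\[
Z^\Omega_\beta=\sum_{a=1}^N\Coeff_{q^0}\left[\frac{u\,y_1\cdots y_N\;\tilde q^{-\beta^2/2}}{\sigma^3J\,\Delta(q)\det(1-K\bC)^{12}}
\exp\left(\frac{\tA(\varphi\cdot\beta)}u+\frac{\tC(\varphi,\varphi)}{2u^2}+\frac{\tC(\psi s,Y)}{u^2}\right)\right].
\]
Each summand is evaluated at the solution of \eqref{constraints}, and classes in $H^2(S)$ are contracted by the intersection form.
\end{thm}

For $\Omega=1$ we have $P=1$ and $K=0$. If also $t=0$, then $(\sigma,b,J)=(u,0,1)$, and we obtain the formula conjectured in \cite[Section 0.2]{O1}. For $t\ne0$ we obtain all descendents of $1$, without the hypothesis of the recursion in \cite{O1}.

Every multiplicative characteristic class of the Hodge bundle $\BE$ is a CohFT of rank one, so the theorem evaluates all Hodge integrals with descendents. It also evaluates products.

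\begin{cor}\label{product}
Let $X$ be a smooth Fano variety whose small quantum cohomology is semisimple at a value $Q$ of the Novikov variables. Let $\Omega$ be its CohFT at $Q$, and define $\mathsf S_X$ by
$(\mathsf S_Xv,v')=(v,v')+\sum_{d\neq0,k\ge0}Q^d\psi^{-k-1}\langle\tau_k(v)\tau_0(v')\rangle^X_{0,d}$.
The connected reduced descendent potential of $S\times X$ in the classes $(\beta,d)$, weighted by $Q^d$, is $\CF^\Omega_\beta([\mathsf S_X\gamma]_+)$, where $[\,\cdot\,]_+$ discards negative powers of $\psi$.
\end{cor}

\subsection{Two evaluations by theta functions}
If $\Omega$ comes from a rational spectral curve, then $\tA,\tC,\tilde q$ are periods of that curve with one handle attached. In the next two cases this removes all infinite matrices and implicit equations.

Let $\gamma_1,\dots,\gamma_n\in H^*(S)$ be homogeneous of positive degree, with $D=\sum_i\deg_\BC\gamma_i$. Given indices $k_1,\dots,k_n$ and series $\mathsf A_k,\mathsf B_k,\mathsf C_{kl}$, put
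\[
\mathsf W=\sum\ \prod_{\{i\}}\big((\gamma_i,\beta)\mathsf A_{k_i}+(\gamma_i,1)\mathsf B_{k_i}\big)\prod_{\{i,j\}}(\gamma_i,\gamma_j)\mathsf C_{k_ik_j},
\]
summed over all partitions of $\{1,\dots,n\}$ into singletons and pairs. We write $[f]^\circ=f-f|_{u=0}$. Residues below are taken at fixed $u\neq0$.

\begin{thm}\label{P1}
Let $\omega\in H^2(\p^1)$ be the point class. Set
\begin{gather*}
h_k(z)=\frac{\Theta(u)^{k+1}}{(k+1)!}\big(\zeta(z)-\zeta(z+u)+2\zeta(u)\big)^{k+1},\\
\mathsf A_k=A(h_k),\qquad \mathsf B_k=\big[\Res_{z=0}h_{k+1}(z)\big(\zeta(z+u)-\zeta(z)\big)\big]^\circ,\qquad \mathsf C_{kl}=[C(h_k,h_l)]^\circ .
\end{gather*}
For $k_i\geq0$ satisfying the dimension constraint $D+\sum_ik_i=2d+1$, the connected reduced invariants are given by
\[
\sum_{g\ge0}(-1)^gu^{2g-3+D}\Big\langle\prod_{i=1}^n\tau_{k_i}(\gamma_i\boxtimes\omega)\Big\rangle^{S\times\p^1}_{g,(\beta,d)}
=\Coeff_{q^{\beta^2/2}}\frac{\mathsf W}{\Theta(u)^3\Delta(q)} .
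\]
\end{thm}

\begin{thm}\label{hodge}
For integers $k\ge1$ set
\begin{gather*}
h_k(z)=-\frac{k!}{k^{k+1}}\left(\frac{\Theta(u)\Theta(z-u)}{u\,\Theta(z)}\,e^{u\zeta(z-u)+u\zeta(u)}\right)^k,\\
\mathsf A_k=A(h_k),\qquad \mathsf B_k=\Big[-\frac uk\Res_{z=0}h_k(z)\zeta'(z-u)\Big]^\circ,\qquad \mathsf C_{kl}=[C(h_k,h_l)]^\circ .
\end{gather*}
Then for all $k_i\geq1$,
\[
\sum_{g\ge0}u^{2g-2+D}\int_{[\Mbar_{g,n}(S,\beta)]^{\red}}c(\BE)\prod_{i=1}^n\frac{\mathrm{ev}_i^*\gamma_i}{1+k_i\psi_i}
=\Coeff_{q^{\beta^2/2}}\frac{\mathsf W}{\Theta(u)^2\Delta(q)} .
\]
\end{thm}

The last integral is a polynomial in the $k_i$, so Theorem~\ref{hodge} determines every stationary linear Hodge integral. The first values, $\mathsf A_0=\Theta(u)$ in Theorem~\ref{P1} and $\mathsf A_1=\Theta(u)^2/u$ in Theorem~\ref{hodge}, recover \cite[Propositions 1 and 2]{O2}.

\subsection{Polynomial behaviour}
Consider a coefficient $\langle\prod_i\tau_{k_i}(\gamma_i)\rangle_\beta$ of $Z^1_\beta$ at $u=1$, with $\beta^2\neq0$. Suppose that $r$ of the $\gamma_i$ equal $1$, that $r'$ lie in $\beta^\perp\subset H^2(S)$, that $r''$ equal $\pt$, and that the rest equal $\beta$. For each insertion of the first two kinds assume $k_i\ge1$ and multiply by $(-4)^{k_i-1}(2k_i-1)!!$. For each other insertion multiply by $(-4)^{k_i}(2k_i+1)!!$. Put $n=\beta^2/2+1-r'/2-r''$.

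\begin{thm}\label{poly}
Fix any subset of the $k_i$. The normalized invariant is a polynomial of degree at most $2n+r$ in the remaining $k_i$, in the range $k_i\ge n+2$ for $\gamma_i=1$ and $k_i\ge n$ otherwise.
\end{thm}

This is the strong form \cite[Section 3.3]{O1} of the polynomiality conjecture, with the degree read as an upper bound.

\subsection{Plan of the paper}
Section 1 collects known results. Section 2 treats $\Omega=1$. It develops Oberdieck's idea of combining the holomorphic anomaly equation with monodromy, and fixes the initial data by the Virasoro constraints of a rational elliptic surface. Section 3 applies Givental's formalism \cite{Giv}. Section 4 proves Theorems~\ref{P1} and~\ref{hodge}, using the dictionary between $R$-matrices and spectral curves \cite{DOSS,Ey} and classical sewing \cite{Ya}. In that language \eqref{constraints} are period conditions as in the Whitham hierarchy \cite{Kr}. Section 5 proves Theorem~\ref{poly}.

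\section{Background}
\subsection{The series $A_k$ and $C_{kl}$}
On $\BC/(2\pi i\BZ+\BZ\log q)$ the functions $z$ and $\zeta$ have periods $(2\pi i,\log q)$ and $(0,-1)$. For a Laurent series $g$, the function $\hat g(z)=\Res_{z'=0}g(z')\zeta(z-z')$ has the polar part of $g$ at the origin, no other poles, and periods $(0,-A(g))$. We have $C(f,g)=\Res_{z=0}f\,d\hat g$.

Put $x=-\xi^2/2$, and extend $f_k$ to all $k\in\BZ$ by $\partial_xf_k=f_{k-1}$. For $k\geq0$ and $l\in\BZ$ we have $\Res_{z=0}f_k\,df_{-l-1}=(-1)^{k+1}\delta_{kl}$. Therefore
\begin{equation}\label{expansion}
z=\sum_{k\ge0}(-1)^{k+1}A_kf_{-k-1},\qquad \hat f_l=f_l+\sum_{k\ge0}(-1)^{k+1}C_{kl}f_{-k-1}.
\end{equation}
The bilinear relations give $C_{kl}=C_{lk}$. Give $\sigma$ degree $1$ and $b$ degree $2$. The substitution $z\mapsto\sigma z$ shows that $A_k/\sigma$ and $C_{kl}$ are polynomials in $\sigma^2,b$, homogeneous of degrees $2k$ and $2k+2l+2$. This makes the matrix operations in Theorem~\ref{main} converge formally. Finally $A_0=\sigma$, $C_{00}=b$, and
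\begin{equation}\label{db}
\partial_bA_k=A_{k-1},\qquad \partial_bC_{kl}=C_{k-1,l}+C_{k,l-1}+\delta_{k0}\delta_{l0},
\end{equation}
where terms with a negative index vanish.

\subsection{Elliptic K3 surfaces}
Let $S$ be elliptic with irreducible fibres, section $B$ and fibre class $F$. Put $W=B+F$ and $\Lambda=\{W,F\}^\perp\subset H^2(S,\BC)$. For $\Omega=1$ and $u=1$ write
\[
\varphi_k=w_kW+v_kF+\alpha_k\quad(\alpha_k\in\Lambda),\qquad Z=\sum_{d\ge-1}q^dZ_{W+dF},\qquad \tilde t_k=t_k-\delta_{k1}.
\]
We use the following results, as stated in \cite[Sections 0.1 and 1]{O1}.

\smallskip\noindent\emph{Monodromy.} Every primitive pair $(S,\beta)$ deforms to one with $\beta=W+dF$. The series $Z_\beta$ is invariant under the stabilizer of $\beta$ in $O(H^2(S,\BC))$.

\smallskip\noindent\emph{Quasimodularity.} The coefficient of a monomial in $\Delta Z$ is a quasimodular form. The variables $t_k,v_k,\alpha_k,w_k,s_k$ contribute $2k-2$, $2k$, $2k+1$, $2k+2$, $2k+4$ to its weight. With $D_q=q\frac d{dq}$, the coefficients of $1$ and $s_0$ are $1$ and $D_qG_2=B_0$ \cite{BL}. We have $[\partial_{G_2},D_q]=-2\,\mathrm{wt}$, where $\mathrm{wt}$ multiplies by the weight.

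\smallskip\noindent\emph{Holomorphic anomaly equation} \cite{OPix}. Let $\partial_{k,\alpha}$ insert $\tau_k(\alpha)$, and let
\[
\mathsf T=\partial_{G_2}-2\partial_{t_0}\partial_{v_0}+2\sum_ls_l\partial_{v_{l+1}}+\sum_{l,m}(\alpha_l,\alpha_m)\partial_{v_l}\partial_{v_m}.
\]
Modulo terms quadratic in $w$,
\begin{equation}\label{HAE}
\mathsf TZ=\sum_kw_k\Big(-2\partial_{t_{k+1}}+20\,\partial_{v_k}+2\sum_l\partial_{k,\alpha_l}\partial_{v_l}\Big)Z .
\end{equation}
The string and divisor equations also hold.

\subsection{The rational elliptic surface}
Let $S'$ be a rational elliptic surface with irreducible fibres. Let $Z'$ be the series of its ordinary disconnected invariants in the classes $B+dF$, written in the same variables with $W=B+F/2$. The next lemma is the degeneration argument of \cite{MPT}.

\begin{lemma}\label{split}
There are $\fa_k,\fb_k\in\BC[[q,t,w]]$ such that $\partial_{v_k}Z=\fa_kZ$ and $\partial_{s_k}Z=\fb_kZ$. The series $Z'$ satisfies the same equations.
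\end{lemma}
\begin{proof}
Degenerate either surface to the normal cone of a smooth fibre $E$. Write $(v,s)=(v',s')+(v'',s'')$, and specialize the second summand to $\p^1\times E$. All other insertions are pulled back from the surface, so only $t$ and $w$ restrict nontrivially to $\p^1\times E$. A curve of class $B+dF$ is the union of $B$ and fibres. The relative evaluation map on the side of the surface is therefore constant, and only one K\"unneth component of the diagonal of $E$ contributes.

The degeneration formula thus has the form $Z^{\rm rel}(t,w,\alpha,v',s')\,Z^{\rm cap}(t,w,v'',s'')$, with the same cap for $S$ and $S'$. Hence translation by $(v'',s'')$ multiplies $Z$ and $Z'$ by one and the same series in $t,w,v'',s''$. Since $qZ$ is a unit, this series is multiplicative in $(v'',s'')$. It is therefore the exponential of a linear form.
\end{proof}

The quantum cohomology of $S'$ is generically semisimple \cite{Bay}, so the Virasoro constraints $L_nZ'=0$ hold \cite{Giv,Tel}. For $n\ge1$, with $[c]_n=c(c+1)\cdots(c+n)$,
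\begin{align*}
L_n={}&\sum_k\Big([k-\tfrac12]_n\tilde t_k\partial_{t_{k+n}}+[k+\tfrac12]_n(w_k\partial_{w_{k+n}}+v_k\partial_{v_{k+n}})+[k+\tfrac32]_ns_k\partial_{s_{k+n}}\Big)\\
&+\sum_{i+j=n-1}(-1)^{i+1}\Big([-i-\tfrac12]_n\partial_{v_i}\partial_{w_j}+[-i-\tfrac32]_n\partial_{s_i}\partial_{t_j}\Big)+L'_n .
\end{align*}
Here $L_n'$ consists of operators in $\alpha$ alone, and of the terms involving $c_1(S')=F$. The latter are multiples of $\tilde t_i\partial_{v_j}$, $w_i\partial_{s_j}$ and $\partial_{v_i}\partial_{s_j}$. By Lemma~\ref{split}, $L'_nZ'/Z'$ is independent of $v$. The coefficient of $v_k$ in $L_nZ'/Z'$ therefore gives
\begin{equation}\label{vir}
X_n\fa_k+[k+\tfrac12]_n\fa_{k+n}=0,
\end{equation}
where
\begin{align*}
X_n={}&\sum_k\Big([k-\tfrac12]_n\tilde t_k\partial_{t_{k+n}}+[k+\tfrac12]_nw_k\partial_{w_{k+n}}\Big)\\
&+\sum_{i+j=n-1}(-1)^{i+1}\Big([-i-\tfrac12]_n\fa_i\partial_{w_j}+[-i-\tfrac32]_n\fb_i\partial_{t_j}\Big).
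\end{align*}

\section{The untwisted theory}
In this section $\Omega=1$ and $u=1$. A \emph{Gaussian datum} consists of $\CN\in q^{-1}\BC[[q,t]]$ and $\CA_k,\CB_k,\CC_{kl}=\CC_{lk}\in\BC[[q,t]]$. It defines the series
\begin{equation}\label{gauss}
\Coeff_{q^{\beta^2/2}}\Big[\CN\exp\Big(\sum_k(\varphi_k,\beta)\CA_k+\sum_ks_k\CB_k+\frac12\sum_{k,l}(\varphi_k,\varphi_l)\CC_{kl}\Big)\Big].
\end{equation}
Theorem~\ref{main} asserts that $Z_\beta$ is given by the \emph{explicit datum}
\begin{equation}\label{explicit}
\CN=\frac1{\sigma^3J\Delta},\qquad \CA_k=A_k,\qquad \CB_k=\sum_lC_{k+1,l}Y_l,\qquad \CC_{kl}=C_{kl},
\end{equation}
evaluated at the solution near $(\sigma,b)=(1,0)$ of
\[
c_1:=\sum_kA_kY_k=1,\qquad c_2:=\sum_kC_{0k}Y_k-t_0=0 .
\]
We show that $Z_\beta$ is Gaussian, and then that both data satisfy equations with a unique solution.

\subsection{The Gaussian shape}
Sum \eqref{gauss} over $\beta=W+dF$ with weights $q^d$. By Lagrange inversion, the sum satisfies the equations of Lemma~\ref{split} with
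\begin{equation}\label{ab}
\fa_k=\CA_k(q')+\sum_l\CC_{kl}(q')w_l,\qquad \fb_k=\CB_k(q'),\qquad q=q'e^{-\sum_lw_l\CA_l(q')}.
\end{equation}

\begin{prop}
There is one Gaussian datum which gives $Z_\beta$ for all primitive $\beta$.
\end{prop}
\begin{proof}
Let $\CN=Z|_{\varphi=s=0}$, $\CA_k=\fa_k|_{w=0}$ and $\CB_k=\fb_k|_{w=0}$. By $O(\Lambda)$-invariance, the part of $Z|_{w=v=s=0}$ quadratic in $\alpha$ has the form $\frac12\CN\sum(\alpha_k,\alpha_l)\CC_{kl}$. This defines a datum.

Suppose that $Z$ and the series of this datum first differ in degree $m\geq1$ in $(\varphi,s)$. Let $H$ be the difference in that degree, in class $\beta=W+dF$. Both series have logarithmic derivatives in $v$ and $s$ which depend only on $t,w$. Hence $\partial_{v_k}H$ and $\partial_{s_k}H$ depend only on $t$ and the $w_l=(\varphi_l,F)$.

Choose an isotropic $0\neq\alpha\in\Lambda$. By Witt's theorem the stabilizer of $\beta$ moves $F$ to $F+\lambda\alpha$ for every $\lambda\in\BC$. Thus $\partial_{s_k}H$ also depends only on $t$ and the $(\varphi_l,F+\alpha)$, so it is independent of $\varphi$. It vanishes by homogeneity if $m>1$, and by the choice of $\CB_k$ if $m=1$.

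Next write $\partial_{v_k}H=H_k(w)$, which is homogeneous of degree $m-1$. Invariance gives
\[
\partial_{v_k}H+\lambda\,\partial_{k,\alpha}H=H_k\big((\varphi_l,F+\lambda\alpha)_l\big).
\]
If $m\ge3$, the coefficient of $\lambda^{m-1}$ gives $H_k=0$. If $m=2$, take the coefficient of $\lambda$ and restrict to $\varphi_l\in\Lambda$; then $H_k=0$ by the choice of $\CC_{kl}$. If $m=1$, then $H_k=0$ by the choice of $\CA_k$. The orbit of $F$ spans $H^2(S,\BC)$, so $H=0$ for every $d$. This is a contradiction.
\end{proof}

We call this the \emph{geometric datum}.

\subsection{Descendents of $1$}
For either datum let
\begin{gather*}
Z_*=\CN\exp\Big(\sum v_k\CA_k+\sum s_k\CB_k+\frac12\sum(\alpha_k,\alpha_l)\CC_{kl}\Big),\\
\mathsf E=\sum_k\Big((2k-2)t_k\partial_{t_k}+(2k+1)(v_k\partial_{v_k}+\partial_{k,\alpha_k})+(2k+4)s_k\partial_{s_k}\Big).
\end{gather*}

\begin{prop}\label{flow}
For both data, $Z_*$ satisfies the string equation and, for all $k\geq0$,
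\begin{equation}\label{star}
\partial_{t_{k+1}}Z_*=(\mathsf E+2k-2)(\CA_kZ_*)+\partial_{t_0}(\CC_{k0}Z_*)-\sum_ls_l\CC_{k,l+1}Z_* .
\end{equation}
\end{prop}
\begin{proof}
\emph{The geometric datum.} At $w=0$ we have $Z=Z_*$ and
\[
\partial_{w_k}Z=D_q(\CA_kZ_*)+\sum_l\CC_{kl}v_lZ_* .
\]
Put $\nabla=\partial_{G_2}-2\CA_0\partial_{t_0}$. The equation $\mathsf TZ_*=0$ gives
\begin{equation}\label{nabla}
\nabla\CA_k=0,\qquad \nabla\CB_k=-2\CA_{k+1},\qquad \nabla\CC_{kl}=-2\CA_k\CA_l .
\end{equation}
Since $\mathsf T$ commutes with $\partial_{v_k}$, we have $\mathsf TD_q(\CA_kZ_*)=-2\,\mathrm{wt}(\CA_kZ_*)$. By \eqref{nabla},
\begin{align*}
\mathsf T\Big(\sum_l\CC_{kl}v_lZ_*\Big)={}&-2\sum_lv_l\CA_l\CA_kZ_*-2\partial_{t_0}(\CC_{k0}Z_*)+2\sum_ls_l\CC_{k,l+1}Z_*\\
&+2\sum_{l,m}(\alpha_l,\alpha_m)\CC_{kl}\CA_mZ_* .
\end{align*}
Insert this into the coefficient of $w_k$ in \eqref{HAE}. The last sum cancels against the last term of \eqref{HAE}. What remains is \eqref{star}, because $\mathrm{wt}+10+\sum v_l\partial_{v_l}$ acts on $\CA_kZ_*$ as $\mathsf E+2k-2$.

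\emph{The explicit datum.} For a function $\Psi$ of $\sigma,b$ and the insertions, let $\langle\Psi\rangle$ be the value of $\Psi/J$ at the solution of $(c_1,c_2)=(u_1,u_2)$. It is the residue of $\Psi\,d\sigma\,db/((c_1-u_1)(c_2-u_2))$. Hence
\[
\partial_{t_j}\langle\Psi\rangle=\langle\partial_{t_j}\Psi\rangle-\sum_{i=1,2}\partial_{u_i}\langle\Psi\,\partial_{t_j}c_i\rangle .
\]
Take $\Psi$ to be $\sigma^{-3}\Delta^{-1}$ times the exponential in $Z_*$. At $(u_1,u_2)=(1,0)$ we get
\[
\partial_{t_{k+1}}Z_*=\partial_{u_1}\langle A_k\Psi\rangle+\partial_{u_2}\langle C_{k0}\Psi\rangle-\sum_ls_l\CC_{k,l+1}Z_* .
\]
The variable $t_0$ enters only through $t_0+u_2$, so $\partial_{u_2}=\partial_{t_0}$. Give $u_i$ degree $i$, and grade the insertions by $-\mathsf E$. Then $\langle A_k\Psi\rangle$ is homogeneous of degree $2k-2$, so $\partial_{u_1}$ acts on it as $\mathsf E+2k-2$. This proves \eqref{star}.

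By \eqref{db}, the vector field $\partial_b+\partial_{t_0}-\sum t_{k+1}\partial_{t_k}$ annihilates $\sigma,c_1,c_2$ and $J$. It sends $\sum_lC_{k+1,l}Y_l$ to $\sum_lC_{kl}Y_l$, which for $k=0$ equals $t_0$ on $c_2=0$. Together with \eqref{db}, this is the string equation.
\end{proof}

These equations determine a datum from its value at $t=0$, by induction on the degree in $t$. At $t=0$ they say that $\partial_{t_0}$ acts on $\CA_k,\CC_{kl}$ by the rules \eqref{db}, and that
\begin{equation}\label{dt}
\begin{aligned}
\partial_{t_{j+1}}\CA_k&=(2k+1)\CA_j\CA_k+\CC_{j0}\,\partial_{t_0}\CA_k,\\
\partial_{t_{j+1}}\CC_{kl}&=(2k+2l+2)\CA_j\CC_{kl}+\CC_{j0}\,\partial_{t_0}\CC_{kl}.
\end{aligned}
\end{equation}

\subsection{The stationary theory}
\begin{lemma}
The series \eqref{ab} of the explicit datum satisfy \eqref{vir}.
\end{lemma}
\begin{proof}
We may take $0<|q|<1$ and $t,w$ small, with finitely many nonzero entries. On the torus with parameter $q'$, the expansions \eqref{expansion} give
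\begin{align*}
U_1&:=z+\sum_kw_k\hat f_k=\sum_{k\ge0}w_kf_k+\sum_{i\ge0}(-1)^{i+1}\fa_if_{-i-1},\\
U_2&:=-\sum_kY_k\hat f_k=\sum_{k\ge0}\tilde t_kf_{k-1}+\sum_{i\ge0}(-1)^{i+1}\fb_if_{-i-2}.
\end{align*}
These are odd abelian integrals, regular away from the origin, with periods $(2\pi i,\log q)$ and $(0,1)$. Conversely, take nearby $(\sigma,b,q')$ and a nearby pair of such integrals with these periods. Read off $t,w$ from their expansions. Then $c_1=1$, $c_2=0$ and the last equation of \eqref{ab} hold. So the pair is the one attached to $(t,w,q)$.

The punctured torus is the double cover of the $x$-line branched along a cubic. Pull it back by $x\mapsto x+\epsilon x^{n+1}$, where $\epsilon^2=0$. The result is again a double cover branched along a cubic. The integrals pull back to $U_i+\epsilon x^{n+1}\partial_xU_i$, with unchanged periods. Since $x^{n+1}\partial_xf_k=[k+\frac12]_nf_{k+n}$, the induced variation of $(t,w)$ is exactly $X_n$. Comparing the coefficients of $f_{-k-1}$ in the variation of $U_1$ gives
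\[
(-1)^{k+1}X_n\fa_k=(-1)^{k+n+1}[-k-n-\tfrac12]_n\,\fa_{k+n}.
\]
This is \eqref{vir}.
\end{proof}

\begin{prop}\label{untwisted}
The geometric and explicit data coincide.
\end{prop}
\begin{proof}
It suffices to compare them at $t=0$. There both satisfy
\[
\CN=\Delta^{-1},\quad \CA_0=1,\quad \CA_1=2G_2,\quad \CC_{00}=0,\quad \CB_k=\CC_{k+1,0},\quad \CB_0=B_0 .
\]
For the geometric datum this follows from \cite{BL}, the divisor equation and \eqref{nabla}. The series $\CA_k$ and $\CC_{kl}$ have weights $2k$ and $2k+2l+2$. Assume that the data agree in weights below $2m$, where $m\ge2$, and let $\delta$ denote their difference in weight $2m$.

At $t=w=0$ we have $\partial_{w_l}\fa_k=\CA_lD_q\CA_k+\CC_{kl}$ and
\begin{align*}
4X_1&=-3\partial_{t_2}+\partial_{w_0}-3\CB_0\partial_{t_0},\\
8X_2&=-15\partial_{t_3}+3\partial_{w_1}+3\CA_1\partial_{w_0}-3\CB_0\partial_{t_1}-15\CB_1\partial_{t_0}.
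\end{align*}
Evaluate at this point the relation \eqref{vir} for $n=1$, its $w_l$-derivative, and \eqref{vir} for $n=2$. Remove the $t$-derivatives by \eqref{dt} and the string equation. The resulting identities are homogeneous in weight. A term which contains $D_q$, or two factors of positive weight, is the same for both data. We are left with
\begin{align}
(2m-1)(2m+1)\,\delta\CA_m+\delta\CC_{m-1,0}&=0&&(m\ge2),\label{r1}\\
(2k+1)(2k+3)\,\delta\CC_{k+1,l}+(2l+1)(2l+3)\,\delta\CC_{k,l+1}&=0&&(m\ge3),\label{r2}\\
(2m-3)(2m-1)(2m+1)\,\delta\CA_m+3\,\delta\CC_{m-2,1}&=0&&(m\ge4),\label{r3}
\end{align}
where $k+l=m-2$. For $m=2$ we have also used $\delta\CB_0=0$.

For $m=2$, equation \eqref{r1} gives $\delta\CA_2=0$. For $m=3$, the geometric series $\CB_1$ satisfies $\partial_{G_2}\CB_1=2B_0-2A_2$ by \eqref{nabla}. Its constant term vanishes because the curve $B$ does not move. These conditions determine a quasimodular form of weight $6$, and
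\[
B_1=-\tfrac83G_2^3+\tfrac43G_2G_4-\tfrac7{360}G_6
\]
satisfies them. So $\delta\CC_{20}=0$. For $m\ge4$, equations \eqref{r1}, \eqref{r3} and the case $l=0$ of \eqref{r2} give $2m(2m-3)\,\delta\CC_{m-1,0}=0$. For all $m\ge3$, equations \eqref{r1} and \eqref{r2} now show that every difference of weight $2m$ vanishes.
\end{proof}

The dimension constraint and the homogeneity used in Proposition~\ref{flow} restore the variable $u$. This proves Theorem~\ref{main} for $\Omega=1$.

\section{Twisting by a semisimple theory}
\subsection{The case $R=1$}
Let $\mathsf f_0(t),\mathsf f_1(t)$ be the potentials of a point in genus $0$ and $1$. The virtual class of constant maps to $S$ gives
\[
\CF^1_0=u^{-2}\Big(\sum_ks_k\partial_{t_k}\mathsf f_0+\frac12\sum_{k,l}(\varphi_k,\varphi_l)\partial_{t_k}\partial_{t_l}\mathsf f_0\Big)+24\,\mathsf f_1 .
\]
By \eqref{db}, $C_{kl}(0,b)=b^{k+l+1}/(k!\,l!\,(k+l+1))$. At $\sigma=0$ the equation $c_2=0$ thus reads $b=\sum t_kb^k/k!$. At its solution, the classical formulas for a point \cite{DW} become
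\[
\partial_{t_k}\partial_{t_l}\mathsf f_0=C_{kl},\qquad \partial_{t_k}\mathsf f_0=\sum_lC_{k+1,l}Y_l,\qquad e^{24\mathsf f_1}=1/\partial_bc_2 .
\]
The degree zero part $\Omega^{\rm top}$ of $\Omega$ is the direct sum of the rank one theories $y_c^{2-2g-n}$. The $c$-th summand rescales $(u,\gamma)$ by $1/y_c$. Multiply Proposition~\ref{untwisted} for the summand $a$ by $\exp\CF_0$ for all other summands, and sum over $a$. This gives Theorem~\ref{main} for $\Omega^{\rm top}$.

\subsection{The action of $R$}
Let $\epsilon^2=0$ and $\CD^\Omega=\exp(\CF_0^\Omega+\epsilon\CF^\Omega_\beta)$. Givental's operator is
\[
(\widehat R\CD)(\gamma)=\Big(e^{\frac{u^2}2K(\partial_\varphi,\partial_\varphi)+u^2K(\partial_t,\partial_s)}\CD\Big)\big(P\gamma+\psi(\one-P\one)\big).
\]

\begin{lemma}\label{givental}
$\CD^\Omega=(1+\epsilon\kappa)\widehat R\,\CD^{\Omega^{\rm top}}$ for a scalar $\kappa$ independent of $\gamma$.
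\end{lemma}
\begin{proof}
By the splitting formulas for the reduced class (see \cite[Section 3]{OP}), the constant maps plus $\epsilon$ times the reduced classes form a CohFT on $H^*(S)$. Take its product with $\Omega$ and insert the graph sum for $\Omega$. This shows that $\widehat R$ carries the ancestor potential for $\Omega^{\rm top}$ to that for $\Omega$.

Descendent and ancestor classes differ along rational tails contracted by the map to $\Mbar_{g,n}$. The class $\Omega$ is pulled back along this map. The usual comparison \cite{KM}, \cite[Section 5]{Giv} therefore applies: up to a scalar, $\CD^\Omega$ is obtained from the ancestor potential by the quantization of $(1\otimes\mathsf S_S)^{-1}$. Here $\mathsf S_S$ is the two-point operator of $S$. It has the form $1+\epsilon\,\mathsf s(\psi^{-1})$ with $\mathsf s$ a polynomial, and it commutes with $R\otimes1$. The two quantizations hence commute up to a scalar. All these scalars equal $1$ modulo $\epsilon$.
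\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We apply $\widehat R$ to the $a$-th summand for $\Omega^{\rm top}$. The Gaussian and Lagrange formulas below are first applied with $K$ multiplied by a formal parameter. That parameter may then be set to $1$. Indeed, each coefficient of the graph sum is finite, and the resulting expressions converge $(u,t)$-adically, since the degrees of $A_k$ and $C_{kl}$ in $\sigma,b$ are positive and tend to infinity.

\emph{The variables $\varphi$.} For a symmetric matrix $M$ and a row vector $\ell$,
\begin{multline*}
e^{\frac12K(\partial,\partial)}e^{\ell\phi+\frac12\phi^TM\phi}
=\det(1-KM)^{-1/2}\\
\cdot\exp\Big(\ell(1-KM)^{-1}\big(\phi+\tfrac12K\ell^T\big)+\tfrac12\phi^TM(1-KM)^{-1}\phi\Big).
\end{multline*}
Apply this in each of the $22$ directions of $H^2(S)$, and substitute $P\varphi$. We obtain the factor $\det(1-K\bC)^{-11}$, the two terms of the theorem which contain $\varphi$, and the replacement of $q^{-\beta^2/2}$ by $\tilde q^{-\beta^2/2}$.

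\emph{The variables $t,s$.} The exponent is linear in $s$. By the Lagrange--Good formula \cite{Good}, the operator $e^{u^2K(\partial_t,\partial_s)}$ sends $G(t)e^{s\cdot H(t)/u^2}$ to its value at the solution of $t^*=t+KH(t^*)$, divided by $\det(1-K\,\partial H/\partial t^*)$.

Let $Y^*$ be attached to $t^*$ as $Y$ is to $t$. Put $\pi=\bC Y^*$ and $\tilde t=t-\psi\one$, so that $H_l=\pi_{l+1}$. After the substitution in $\widehat R$, the unknowns $(\sigma,b,t^*)$ solve
\begin{equation}\label{system}
\bA Y^*=u,\qquad \pi_0-t_0^*=0,\qquad E_k:=\tilde t^*_k-(P\tilde t)_k-\sum_lK_{kl}\pi_{l+1}=0\quad(k\geq0).
\end{equation}
By the Schur complement formula, the old Jacobian times the new determinant is the Jacobian of the whole system \eqref{system}.

The definition of $K$ gives
\begin{equation}\label{Krec}
K_{k0}=-P_{k+1},\qquad K_{0l}=-P_{l+1}^T,\qquad K_{k+1,l}+K_{k,l+1}=-P_{k+1}P_{l+1}^T .
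\end{equation}
Put $\chi=\sum_lP_l^T\pi_l-t_0$. Since $(P\tilde t)_{k+1}=P_{k+1}t_0-(PY)_k$, we find
\[
E_0=\chi-(\pi_0-t_0^*),\qquad -E_{k+1}=(Y^*-K\pi-PY)_k-P_{k+1}\chi .
\]
Constant row operations therefore turn \eqref{system} into
\[
\bA Y^*=u,\qquad \chi=0,\qquad t_0^*=\pi_0,\qquad (1-K\bC)Y^*=PY .
\]
Eliminating $t_0^*$ and $Y^*$ leaves exactly \eqref{constraints}. The total Jacobian is $J\det(1-K\bC)$, with the sign fixed by the case $R=1$. This supplies the twelfth power of the determinant. The exponent linear in $s$ becomes
\[
u^{-2}\sum_l\eta\big((Ps)_l,\pi_{l+1}\big)=u^{-2}\,\tC(\psi s,Y).
\]

It remains to show that $\kappa=0$. At $\gamma=0$ we have $\tA(\one)=u$. So there the derivative of our formula in the direction $\one\otimes L$, for $L\in H^2(S)$, is $(L,\beta)$ times its value. The same holds for $Z^\Omega_\beta$ by the divisor equation. The difference $\kappa\exp\CF_0^\Omega$ has derivative zero in this direction, so $\kappa=0$.
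\end{proof}

\begin{proof}[Proof of Corollary~\ref{product}]
The proof of the product formula \cite{Beh} applies to the reduced obstruction theory. It identifies the ancestor potential of $S\times X$ over $\BC[\epsilon]/(\epsilon^2)$ with the $\Omega$-twisted ancestor potential of $S$. It also shows that the small quantum product is the tensor product of those of the factors. The two-point operator is determined by quantum multiplication by divisors, so it equals $\mathsf S_X\otimes\mathsf S_S$.

Now pass to descendents as in Lemma~\ref{givental}. The quantization of $\mathsf S_X^{-1}$ substitutes $[\mathsf S_X\gamma]_+$ and multiplies by a factor free of $\epsilon$. This proves the claim up to an additive constant, which vanishes by the divisor equation.
\end{proof}

\section{Attaching a handle}
\subsection{Rational spectral curves}
Let $dx$ be a rational differential on $\Sigma=\p^1$ whose zeros $o_1,\dots,o_N$ are simple. Choose coordinates $\xi_c$ with $x-x(o_c)=-\xi_c^2/2$. Near $o_c$ we read $f_k$ as a function of $\xi_c$, and parity refers to $\xi_c\mapsto-\xi_c$. For $k\ge0$ let $\vartheta^c_k$ be a rational function whose only pole is at $o_c$, with polar part $(-1)^{k+1}f_{-k-1}$.

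We call $(\Sigma,x)$ a \emph{spectral curve} for $\Omega$ if the odd part of $\vartheta_0^c$ at $o_{c'}$ is $-\sum_l(P_l)_{c'c}f_{l-1}$ for all $c,c'$. A function $\Phi$, holomorphic near all $o_c$, \emph{represents} $\mu\in V[[\psi]]$ if its odd part at each $o_c$ is $\sum_k\eta(e_c,(P\mu)_k)f_k$.

\begin{lemma}\label{edge}
On a spectral curve, the regular odd part of $\vartheta^c_k$ at $o_{c'}$ is $\sum_l(K_{lk})_{c'c}f_l$.
\end{lemma}
\begin{proof}
Call the coefficients $K'_{lk}$. By assumption $K'_{l0}=-P_{l+1}$. The residue theorem for $\vartheta^c_k\,d\vartheta^{c'}_l$ shows that $K'$ is symmetric. Comparing polar parts gives
\[
\partial_x\vartheta_k^c=-\vartheta^c_{k+1}-\sum_{c'}(K'_{0k})_{c'c}\,\vartheta_0^{c'}+\text{const}.
\]
Hence $K'$ satisfies \eqref{Krec}, which determines it.
\end{proof}

Let $\Sigma^\circ$ be the complement of small discs $|\xi_c|<\varrho$, and write $\oint=\frac1{2\pi i}\int_{\partial\Sigma^\circ}$. Representatives are assumed holomorphic on larger discs.

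\begin{prop}\label{sew}
Fix $a$, $0<|q|<1$, and small $\sigma\ne0$ and $b_c$. There is a holomorphic function $z$ on $\Sigma^\circ$ which embeds it in $\widetilde\Sigma=\BC/(2\pi i\BZ+\BZ\log\tilde q)$. The two basic cycles of $\widetilde\Sigma$ can be chosen disjoint from $\Sigma^\circ$, and the following hold.
\begin{enumerate}
\item[(i)] $dx$ extends holomorphically over $\widetilde\Sigma\setminus\Sigma^\circ$, with zero periods.
\item[(ii)] If $\Phi$ represents $\mu$, then $\tA(\mu)=\oint\Phi\,dz$. There is a holomorphic function $\theta$ on $\Sigma^\circ$ such that $d(\Phi+\theta)$ extends holomorphically over $\widetilde\Sigma\setminus\Sigma^\circ$, with periods $(0,-\tA(\mu))$.
\item[(iii)] If moreover $\Phi'$ represents $\mu'$, then $\tC(\mu',\mu)=\oint\Phi'\,d\theta$.
\end{enumerate}
\end{prop}
\begin{proof}
Replace the disc at $o_a$ by the region $|\xi|\le\varrho$ of the torus with parameter $q$ and coordinate $z'$, where $\xi^2=\sigma^2(\wp(z')-4G_2)-2b_a$. For $c\ne a$, replace the disc at $o_c$ by the region $|\xi|\le\varrho$ of the projective $z'$-line, where $\xi^2=z'^{-2}-2b_c$. Glue by $\xi=\xi_c$. The result $\widetilde\Sigma$ has genus one.

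Even holomorphic functions on the old discs are functions of $\xi^2$, so they extend over the new pieces. This gives (i). By \eqref{expansion}, the function $f_l+\sum_k(-1)^{k+1}C_{kl}f_{-k-1}$ extends over the corresponding new piece, where $\sigma$ is replaced by $0$ if $c\neq a$. On the handle it has periods $(0,-A_l)$.

For a vector $\pi$ put $\theta_\pi=\sum_{c,k}\pi^c_k\vartheta^c_k$, with all $\vartheta_k^c$ vanishing at a fixed point of $\Sigma^\circ$. For the vectors used below, these sums and the geometric series in $K\bC$ converge when $\sigma,b$ are small. This follows from Cauchy's estimates in the basis of powers of $\xi$, since the branch values of $\xi^2$ on the new pieces tend to zero.

Take $\pi=\bC(1-K\bC)^{-1}P\mu$ and $\theta=\theta_\pi$. By Lemma~\ref{edge}, the regular odd part of $\Phi+\theta$ has coefficient vector $\nu=P\mu+K\pi$. Its polar part is $\sum(-1)^{k+1}\pi_kf_{-k-1}$, and $\pi=\bC\nu$. So $\Phi+\theta$ extends, with periods $(0,-\bA\nu)=(0,-\tA(\mu))$. Moreover $\oint\Phi'd\theta=(P\mu')^T\pi=\tC(\mu',\mu)$.

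Now take $\pi=(1-\bC K)^{-1}\bA^T$, so that $\pi=\bA^T+\bC K\pi$. By both formulas in \eqref{expansion}, the function $z:=\theta_\pi$ extends holomorphically, with periods
\[
(2\pi i,\ \log q-\bA K\pi)=(2\pi i,\ \log\tilde q).
\]
It is therefore the Abel--Jacobi coordinate of $\widetilde\Sigma$. Finally $\oint\Phi\,dz=(P\mu)^T\pi=\tA(\mu)$.
\end{proof}

From now on $t=0$. Then $\CF_0^\Omega=0$, and \eqref{constraints} reads $\tA(\one)=u$, $\tC(V,\one)=0$. Changing variables in the residue at $q=0$, Theorem~\ref{main} becomes
\begin{equation}\label{stationary}
\CF^\Omega_\beta=\sum_a\Coeff_{\tilde q^{\beta^2/2}}\Big[N_a\exp\Big(\frac{\tA(\varphi\cdot\beta)}u+\frac{\tC(\varphi,\varphi)}{2u^2}+\frac{\tC(\psi s,\one)}{u^2}\Big)\Big],
\end{equation}
where $N_a\in u^{-2}\tilde q^{-1}\BC[[u,\tilde q]]$ is independent of $\beta$ and of the insertions. In the rest of this section $\Theta,\zeta,\Delta,A,C$ have parameter $\tilde q$.

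Suppose that $\one$ is represented by a function $y$ with $dy$ rational. Let $\tilde y=y+\theta$ be its correction from (ii), which has periods $(0,-u)$. Suppose that $\mu,\mu'$ are represented by rational functions $\Phi,\Phi'$ whose only pole is a point $o\in\Sigma^\circ$, and normalize $z(o)=0$. Let $h,h'$ be fixed germs on $\Sigma$ at $o$ with the same polar parts as $\Phi,\Phi'$. Then
\begin{equation}\label{residues}
\tA(\mu)=A(h),\qquad \tC(\mu,\one)=\big[\Res_oh\,d\tilde y\big]^\circ,\qquad \tC(\mu',\mu)=[C(h',h)]^\circ .
\end{equation}
The first formula is the residue theorem on $\Sigma^\circ$. For the third, the correction of $\Phi$ equals $\hat h$ up to a constant, so (iii) gives $\Res_oh'\,d\hat h-\Res_oh'\,d\Phi$. The last residue is independent of $u$ and $\tilde q$, and $\tC$ vanishes at $u=0$. The second formula follows in the same way.

We need two more observations. If $z_1,z_2$ are the coordinates of points of $\Sigma^\circ$, then
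\begin{equation}\label{third}
\log\frac{\Theta(z-z_1)}{\Theta(z-z_2)}=\int_{z_1}^{z_2}\zeta(z-z')\,dz'\quad\text{has periods }(0,z_1-z_2).
\end{equation}
Also $\int_{\mathbb R}e^{-\xi^2/2\psi}df_k=\sqrt{2\pi\psi}\,(-\psi)^k$. So the odd parts of $\Phi$ can be read off from the stationary phase expansions of $\int e^{x/\psi}d\Phi$.

\subsection{Linear Hodge integrals}
\begin{proof}[Proof of Theorem~\ref{hodge}]
For $\Omega=c(\BE)$, Mumford's formula \cite{Mu} gives
\[
P=\exp\Big(-\sum_{j\geq1}\frac{\mathrm B_{2j}}{2j(2j-1)}\psi^{2j-1}\Big).
\]
Let $p$ be the coordinate on $\Sigma$. Take $x=\log p-p+1$ and $\xi=p-1+\cdots$. Stirling's formula for $\int e^{x/\psi}dp$ says that $y=p$ represents $\one$. Since $\partial_xp=-1-1/(p-1)$, the pair $(\Sigma,x)$ is a spectral curve for $\Omega$.

Let $h_k=-\frac{k!}{k^{k+1}}(e^p/p)^k$, and let $\Phi_k$ be its polar part at $p=0$. Since $(\partial_x+k)h_k=0$, the only pole of $(\partial_x+k)\Phi_k$ is a simple pole at $p=1$. A telescoping sum gives $\Phi_k'(1)=1$. Hence $\Phi_k$ represents $\mu_k=1/(1+k\psi)$.

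Put $p=0$ at $z=0$, and let $z_1$ be the coordinate of $p=\infty$. By its pole and periods, $\tilde y=p+\theta$ equals $u\zeta(z-z_1)$ up to a constant. The form $d(x+\tilde y)$ has simple poles with residues $1$ at $0$ and $-1$ at $z_1$, and it has periods $(0,-u)$. By \eqref{third}, $z_1=u$ and
\[
e^p/p=e^{1-x}=\text{const}\cdot e^{\tilde y}\,\Theta(z-u)/\Theta(z).
\]

The function $x$ is even, so $\log p$ also represents $\one$. The constraint $\tC(\one,\one)=0$ thus says that $\oint\theta\,dp/p=0$. In other words, $\theta$ has the same value at $p=0$ and $p=\infty$. Normalize this value to zero. Then $\tilde y=u\zeta(z-u)+u\zeta(u)$. As $z\to u$ we have $e^p/p\sim e^{\tilde y}(z-u)/u$, so the constant above is $\Theta(u)/u$. Thus $h_k$ is the function in the theorem.

Since $\psi\mu_k=(\one-\mu_k)/k$, the formulas \eqref{residues} give
\[
\tA(\mu_k)=\mathsf A_k,\qquad \tC(\psi\mu_k,\one)=\mathsf B_k,\qquad \tC(\mu_k,\mu_l)=\mathsf C_{kl}.
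\]
The KKV formula \cite{MPT} states that $\sum_gu^{2g-2}\int\lambda_g$ is the coefficient of $\tilde q^{\beta^2/2}$ in $1/(\Theta(u)^2\Delta)$, for every primitive $\beta$. Hence $N_1=1/(\Theta(u)^2\Delta)$. Expanding \eqref{stationary} finishes the proof.
\end{proof}

\subsection{The threefold $S\times\p^1$}
\begin{proof}[Proof of Theorem~\ref{P1}]
Let $\Omega$ be $(-1)^{g-1}$ times the CohFT of $\p^1$ at $Q=1$. The sign negates the pairing and leaves $R$ unchanged. Take $x=p+1/p$. The $R$-matrix of $\p^1$ is given by the stationary phase expansions of $\int e^{x/\psi}dp/p$ and $\int e^{x/\psi}dp$ at $p=\pm1$ \cite{Giv,DOSS}. In our terms, $y=\log p$ represents $\one$ and $p$ represents $\omega$. Their $x$-derivatives span the $\vartheta_0^c$ modulo constants, so $(\Sigma,x)$ is a spectral curve for $\Omega$.

Let $h_k=x^{k+1}/(k+1)!$, and let $\Phi_k$ be its part with positive powers of $p$, with $\Phi_{-1}=0$. The function $\partial_x\Phi_k-\Phi_{k-1}$ has no poles except simple ones at $p=\pm1$. At these points
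\[
p\,\Phi_k'(p)=\frac{(\pm1)^{k+1}}{\lfloor k/2\rfloor!\,\lceil k/2\rceil!}.
\]
By induction, $\Phi_k$ represents
\[
\mu_k=\psi\mu_{k-1}+\frac{\omega^{k+1}}{\lfloor k/2\rfloor!\,\lceil k/2\rceil!}\qquad(\mu_{-1}=0,\ \omega^2=\one).
\]
From $\langle\tau_{2d-2}(\omega)\rangle^{\p^1}_{0,d}=1/d!^2$ and the string and divisor equations, $\mu_k=[\mathsf S_{\p^1}\psi^k\omega]_+$. This is the insertion required by Corollary~\ref{product}. Since $\tC(V,\one)=0$, we also have $\tC(\psi\mu_k,\one)=\tC(\mu_{k+1},\one)$.

Put $p=\infty$ at $z=0$. The function $\tilde y=\log p+\theta$ has periods $(0,-u)$. By \eqref{third}, the point $p=0$ lies at $z=-u$. After adding a constant to $\theta$,
\[
\tilde y=\log\frac{\Theta(z+u)}{\Theta(z)},\qquad x=\rho\big(\zeta(z)-\zeta(z+u)+c\big)
\]
for some $\rho,c$. The constraints $\oint p\,d\theta=\oint\log p\,d\theta=0$ say that $d\theta$ vanishes at $p=\infty$, and that $\theta$ has equal values at $p=0$ and $p=\infty$. We have $p=x(1+O(z^2))$ near $z=0$, and $p\sim1/x$ near $z=-u$. Hence
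\[
e^\theta=\frac{\Theta(u)}\rho\Big(1+(2\zeta(u)-c)z+O(z^2)\Big),\qquad e^\theta\big|_{z=-u}=\frac\rho{\Theta(u)} .
\]
Therefore $c=2\zeta(u)$ and $\rho=\pm\Theta(u)$. For the plus sign, \eqref{residues} yields the series $\mathsf A_k,\mathsf B_k,\mathsf C_{kl}$ of the theorem. The minus sign multiplies $\mathsf W$ by $(-1)^{D+\sum k_i}=-1$.

Let $N_\pm$ be the sum of the $N_a$ for which $\rho=\pm\Theta(u)$. Invariants without insertions vanish for dimension reasons, so $N_++N_-=0$. If $(L,\beta)=1$, the invariant $\langle\tau_0(L\boxtimes\omega)\rangle_g$ occurs only for $d=0$, where it equals $(-1)^g\int\lambda_g$. The KKV formula then gives
\[
(N_+-N_-)\frac{\Theta(u)}u=-\frac1{\Theta(u)^2\Delta}.
\]
So $N_\pm=\mp u/(2\Theta(u)^3\Delta)$. Expanding \eqref{stationary} proves the theorem.
\end{proof}

\section{Polynomial behaviour}
At $(\sigma,b)=(1,0)$ put
\[
\bar A_k=(-4)^k(2k+1)!!\,A_k,\qquad \bar C_{kl}=(-4)^{k+l}(2k-1)!!\,(2l-1)!!\,C_{kl}.
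\]
By \cite[Sections 3.1 and 3.2]{O1}, $\bar C_{kl}=O(q)$, and each of the following coefficients is a polynomial of degree at most $2j$:
\begin{itemize}
\item $[\bar A_k]_{q^j}$, for $k\ge j$;
\item $[\bar C_{k0}]_{q^{j+1}}$, for $k\ge j+1$;
\item $[\bar C_{kl}]_{q^{j+1}}$, for $k,l\ge\max(j,1)$, and also in $k\geq\max(j,1)$ for any fixed $l\ge1$.
\end{itemize}
We call $j$ the \emph{excess} of the coefficient. Evaluating at $(1,0)$ and $(1,1)$ shows that $[\bar C_{kl}]_{q^1}=-4$ for all $(k,l)\ne(0,0)$.

\begin{proof}[Proof of Theorem~\ref{poly}]
For $t_0=0$, Lagrange inversion gives, in the notation of Proposition~\ref{flow},
\[
\langle\Psi\rangle=\sum_{i,i'\ge0}\frac{\partial_\sigma^i\partial_b^{i'}}{i!\,i'!}\Big[\Psi\Big(\sum_kt_kA_{k-1}\Big)^i\Big(\sum_kt_kC_{k-1,0}\Big)^{i'}\Big]_{\sigma=1,\,b=0}.
\]
By \eqref{explicit}, the invariant is thus a sum of terms whose shapes do not depend on the $k_i$:
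\begin{itemize}
\item Each $\tau_k(1)$ gives $A_{k-1}$ and a derivative $\partial_\sigma$, or $C_{k-1,0}$ and a derivative $\partial_b$, or pairs with some $\tau_l(\pt)$ to give $-C_{k-1,l+1}$.
\item Each other $\tau_l(\pt)$ gives $C_{l+1,0}$.
\item The insertions from $\beta^\perp$ are paired by factors $C$.
\item The insertions of $\beta$ give factors $A$, except for some number $e$ of pairs, which give factors $C$.
\end{itemize}
By \eqref{db}, each $\partial_b$ either lowers an index or turns a factor $C_{00}$ into $1$. Let $\lambda$ be the number of lowerings. The number of surviving factors $C$ is $r''+r'/2+e+\lambda$. After we extract the coefficient of $q^{\beta^2/2}$, the excesses of all factors therefore sum to at most $n-e-\lambda$. The term vanishes if this number is negative.

Consider a varying index, after lowering, in a factor of excess $j$. It is at least $j$. It is at least $j+1$ if it belongs to $1$, to $\pt$, or to a paired $\beta$. If it belongs to $\beta^\perp$ and its partner index is zero, then the partner has been lowered, and again the index is at least $j+1$. In particular, a factor with a varying index never becomes $C_{00}$. The polynomiality statements above therefore apply to every factor throughout the given range.

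The excesses contribute degree at most $2(n-e-\lambda)$. Ratios of double factorials contribute at most $2$ for each pair of $\beta$'s and $1$ for each lowering. Each $\tau_k(1)$ contributes at most $1$ more, through $\partial_\sigma$ or through such a ratio. The total degree is at most $2n+r$.
\end{proof}

\end{document}
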